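\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\low}{\mathrm{low}}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Fukaya categories of del Pezzo surfaces]{Fukaya categories of del Pezzo \\ and almost toric surfaces}
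\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using disk potentials of almost toric fibers, we prove homological mirror symmetry for the Fukaya category of every monotone del Pezzo surface. The mirror is the elliptic surface obtained by compactifying the level sets of the disk potential. We also determine the Fukaya category of every rational symplectic four-manifold with $c_1\cdot[\omega]>0$ whose class avoids one hyperplane. It is split-generated by tori and spheres and decomposes according to the minimal model program, with no smallness assumption on the blow-ups. As examples, the del Pezzo surfaces of degrees three, two and one give the equivariant matrix factorizations of deformations of Klein's polyhedral forms. Mirror symmetry for the cubic surface was established by Sheridan with a different mirror.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

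Sheridan \cite{sheridan} has proved homological mirror symmetry for the Fukaya category of the cubic surface, and the toric del Pezzo surfaces are covered by Cho-Oh \cite{chooh} and Evans-Lekili \cite{el}. In this paper we prove mirror symmetry for all monotone del Pezzo surfaces, and we find generators for the Fukaya categories of most non-monotone almost toric rational surfaces. Our starting point is the disk potential of an almost toric fiber, computed by Pascaleff-Tonkonog \cite{pt} and tropically by Venugopalan-Woodward \cite{vw}. The latter authors note that in low degree its Jacobian ring differs from the quantum cohomology, and they bring up the problem of split generators; Woodward \cite{woodward} studies the Lagrangian spheres that are expected to supply them. The other direction of mirror symmetry, with coherent sheaves on the del Pezzo surface, is due to Auroux-Katzarkov-Orlov \cite{ako}. We follow Seidel's strategy \cite{seidel:icm} of deforming the Fukaya category of a divisor complement, whose mirror is known from Keating \cite{keating} and Hacking-Keating \cite{hk1,hk2}. In the non-monotone case, the link with the minimal model program was proposed by Charest-Woodward \cite{flips}, and Venugopalan-Woodward-Xu \cite{vwx} treat sufficiently small blow-ups.

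Recall that a monotone del Pezzo surface $X$ of degree $d$ has almost toric fibrations with $12-d$ nodes, lying on rays from the image of a monotone fiber $L$ \cite{vianna}. The count of Maslov-index-two disks bounding $L$ is a Laurent polynomial $W_L$ on the torus $\Hom(H_1(L),\C^\times)$. The ray through a node has a primitive direction $m\in H^1(L;\Z)$, which is a cocharacter of this torus.

\begin{definition}
Choose a smooth toric compactification of $\Hom(H_1(L),\C^\times)$ whose fan contains the directions of the nodes. For each node, blow up the point $-1$ of the corresponding boundary divisor, or of its strict transform. The {\em mirror surface} $Y$ is the complement of the strict transform of the toric boundary.
\end{definition}

The potential extends to a proper map $W:Y\to\C$. This is a relatively minimal rational elliptic surface with a fiber of type $I_d$ removed, and it does not change under mutation; see Lutz \cite{lutz}. For $d\le5$ there is one reducible fiber $Y_w=W^{-1}(w)$, and the other singular fibers have type $I_1$. Table \ref{table} lists the potentials from \cite{pt,vw}, together with the finite group $\Gamma\subset SL(2,\C)$ whose McKay graph is the dual graph of $Y_w$.

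\begin{table}[ht]
\[\begin{array}{c|l|r|l|l|l}
d& W_L-w & w&\text{other critical values}&Y_w&\Gamma\\ \hline
5&(1+x)(1+y)(1+x+y)/xy&-3&(5\pm5\sqrt5)/2&I_5&\Z/5\\
4&(1+x)^2(1+y)^2/xy&-4&12&I_1^*&2D_3\\
3&(1+x+y)^3/xy&-6&21&IV^*&2T\\
2&(1+x+y)^4/xy&-12&52&III^*&2O\\
1&(1+x+y)^6/xy^2&-60&372&II^*&2I
\end{array}\]
\caption{Mirrors of the non-toric del Pezzo surfaces. The last four groups are binary polyhedral, of orders $12$, $24$, $48$, $120$.}
\label{table}
\end{table}

Denote by $\Fuk(X)_\lambda$ the Fukaya category of branes with curvature $\lambda$, and by $\MF$ the split closure of the category of matrix factorizations.

\begin{theorem}\label{thm:hms}
Let $X$ be a monotone del Pezzo surface. For every $\lambda\in\C$ there is an equivalence of $\Z/2$-graded $A_\infty$ categories
\[ D^\pi\Fuk(X)_\lambda\simeq\MF(Y,W-\lambda). \]
The Fukaya category is split-generated by local systems on one almost toric fiber together with finitely many Lagrangian spheres. The open-closed and closed-open maps are isomorphisms.
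\end{theorem}

For $d\le5$ the category at $\lambda=w$ is equivalent to the category $\MF^\Gamma(f)$ of equivariant matrix factorizations of an invariant series $f\in\C[[\xi,\eta]]^\Gamma$; see Section \ref{sec:compute}.

We now drop monotonicity. Up to scale and symplectomorphism, a symplectic blow-up $X$ of $\P^2$ is determined by the area $1$ of a line and the areas $b_1\ge b_2\ge\dots$ of the exceptional spheres, normalized so that $b_1+b_2+b_3\le1$ \cite{kk}. Here $b_i=0$ for large $i$. We assume that
\begin{equation}\label{eq:hyp}
c_1\cdot[\omega]=3-\sum b_i>0,\qquad\text{and}\qquad b_1+2b_2\ne1\ \text{ if }\ b_1>1/3 .
\end{equation}
The first condition singles out the almost toric rational surfaces; see Li-Min-Ning \cite{lmn}. Put $t=\min(1/3,(1-b_1)/2)$. If $b_1+2b_2>1$, replace the second exceptional class by the class of the line through the first two points. Let $E_1,\dots,E_k$ be the resulting exceptional spheres of area less than $t$, and let $\delta_1,\dots,\delta_k$ be their areas. Contracting them gives the {\em terminal surface} $(X_0,\omega_0)$ of the minimal model program. Under \eqref{eq:hyp}, either $X_0$ is a del Pezzo surface with $[\omega_0]=tc_1$, or $X_0$ is a sphere bundle with fiber class $F$ and $[\omega_0]=tc_1+\ell F$, $\ell>0$. A {\em point summand} of a category is an orthogonal summand equivalent to modules over the ground field.

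\begin{theorem}\label{thm:rat}
Suppose that $X$ satisfies \eqref{eq:hyp}. The Fukaya category of $X$ over the Novikov field is split-generated by finitely many almost toric fibers and Lagrangian spheres, and the open-closed and closed-open maps are isomorphisms. Its split closure is the orthogonal sum of
\begin{enumerate}
\item one point summand for each sphere $E_j$;
\item if $X_0$ is toric, $\chi(X_0)$ further point summands;
\item if $X_0$ is a del Pezzo surface of degree $d\le5$, one point summand for each fiber of type $I_1$ of its mirror, and one category $\MF^\Gamma(T^tf')$. Here $T$ is the Novikov variable and $f'$ is an invariant series that reduces to $f$ at $T=0$.
\end{enumerate}
\end{theorem}

\begin{example}
Blow up $\P^2$ at eight balls of size $1/3$ and at $k$ further balls of total size less than $1/3$. The Fukaya category consists of $k+1$ point summands and one icosahedral category with Hochschild homology of rank ten.
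\end{example}

The hyperplane excluded in \eqref{eq:hyp} is where the minimal model program ends in a conic bundle with singular fibers. We do not treat that case, and we do not construct a global mirror in the non-monotone setting.

The proof of Theorem \ref{thm:hms} rests on the fact that the deformation of the Fukaya category given by an anticanonical divisor is determined by its first order term. This term is a function on the mirror, and we identify it by evaluating it on the torus $L$. That evaluation is modelled on Tonkonog's description \cite{tonkonog} of the Borman-Sheridan class. For Theorem \ref{thm:rat} we find in addition one torus for each $E_j$, at a crossing of two eigenlines, and we compute the leading part of its potential.

\section{Fukaya categories in dimension four}

In this section we fix the version of the Fukaya category that we use, and prove two lemmas on its deformations.

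\subsection{Branes and potentials}\label{sec:branes}

Let $\Lambda$ be the Novikov field in $T$ with complex coefficients and real exponents, with valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. Let $L$ be an oriented Lagrangian in a compact symplectic four-manifold $X$. A tame almost complex structure $J$ is {\em regular} for $L$ if all simple spheres and all simple disks bounding $L$ are regular. These move in families of dimensions $2c_1-2$ and $\mu-1$ respectively. By Lazzarini's decomposition \cite{lazzarini}, every non-constant sphere then has $c_1\ge1$ and every non-constant disk has $\mu\ge2$. A {\em brane} consists of $L$, a spin structure, a regular $J$, and a local system $\rho:H_1(L)\to\Lambda_0^\times$.

In the construction of \cite[Section 2]{sheridan}, monotonicity serves only to give these two inequalities and to make sums finite. We use that construction over $\Lambda$, with perturbation data equal to the given $J$ along each boundary arc, as in Seidel \cite{seidel:quartic}; see \cite{afooo} for the general theory. It gives the categories $\Fuk(X)_\lambda$ and the open-closed and closed-open maps $\mathcal{OC}$ and $\mathcal{CO}$. In the monotone case we set $T=1$ and work over $\C$.

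For a torus $L$, let $n_\beta$ be the number of Maslov-index-two disks of class $\beta\in H_2(X,L)$ through a generic point. The curvature of the brane is
\[ W_L(\rho)=\sum_\beta n_\beta T^{\omega(\beta)}\rho(\partial\beta). \]
Let $\Psi(L)$ be the least area of a class with $n_\beta\ne0$, as in Shelukhin-Tonkonog-Vianna \cite{stv}. Let $W_L^\low=\sum n_\beta[\beta]$ be the formal sum over the classes of that area. We use the following standard facts.
\begin{enumerate}
\item[(F1)] Distinct local systems on a torus are orthogonal. At a non-degenerate critical point of $W_L$ the Floer cohomology is a non-degenerate Clifford algebra, which is Morita equivalent to the ground field \cite{sheridan}.
\item[(F2)] At a critical point $\rho$, a closed surface $E\subset X-L$ acts through $\mathcal{CO}$ as the scalar $\sum(E\cdot\beta)n_\beta T^{\omega(\beta)}\rho(\partial\beta)$. Branes on which $E$ acts by different scalars are orthogonal \cite{sheridan}.
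\item[(F3)] Changing $J$ changes the potential by a substitution that multiplies each variable by $1$ plus a series in classes of Maslov index zero and positive area \cite{fukaya}. Hence $\Psi(L)$ and $W_L^\low$ are symplectic invariants of the pair $(X,L)$.
\end{enumerate}

The next criterion combines Abouzaid's criterion \cite{abouzaid,sheridan} with the injectivity of $\mathcal{OC}$ on smooth subcategories, due to Ganatra \cite{ganatra:auto} and Sanda \cite{sanda}.

\begin{theorem}\label{thm:gen}
Let $\A_\lambda\subset\Fuk(X)_\lambda$ be homologically smooth full subcategories with finitely many objects in total. Then $\mathcal{OC}$ is injective on $\bigoplus HH_*(\A_\lambda)$. If this space has dimension at least $\dim H^*(X)$, then $\A_\lambda$ split-generates $\Fuk(X)_\lambda$ for every $\lambda$, and $\mathcal{OC}$ and $\mathcal{CO}$ are isomorphisms.
\end{theorem}

\subsection{Graded deformations}

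Let $\A$ be a $\Z$-graded $A_\infty$ category over $\C$ with finitely many objects, whose cohomology is finite-dimensional and lies in non-negative degrees. Let $R$ be $\C$ or $\C[[z_1,\dots,z_k]]$, and let $q$ have degree two. A {\em graded deformation} of $\A$ over $R$ is an uncurved $A_\infty$ structure $\mu_0+q\mu_1+q^2\mu_2+\cdots$ on $\A\otimes R[q]$ in which $\mu_0$ is the structure of $\A$. The cochain $\mu_1$ is a Hochschild cocycle of degree zero. We call its cohomology class $\kappa$ the {\em class} of the deformation.

\begin{lemma}\label{lem:unique}
If $HH^i(\A)=0$ for $i<0$, then graded deformations with the same class are quasi-isomorphic over $R[q]$.
\end{lemma}

\begin{proof}
The argument is an induction on the power of $q$. Transfer both deformations to a minimal model of $\A$. If they agree modulo $q^n$, then the coefficient of $q^n$ in their difference is a cocycle of degree $2-2n$. It is exact, by hypothesis, for $n=1$ as well as for $n\ge2$. A primitive $\gamma$ has degree $1-2n<0$, so it has no component of length zero. Applying the formal diffeomorphism $\mathrm{id}\pm q^n\gamma$ makes the two structures agree modulo $q^{n+1}$. In each arity only finitely many powers of $q$ occur, for degree reasons, so the limit is defined over $R[q]$.
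\end{proof}

\begin{lemma}\label{lem:action}
Let $N$ be an $\A$-module and $g$ an endomorphism of $N$ commuting with all its operations. Suppose that the operations extend to $N[q]/q^2$ and satisfy the module equations over a graded deformation, except that the square of the differential is $qg$. Then $\kappa$ acts on $N$ as $g$.
\end{lemma}

\begin{proof}
The coefficient of $q$ in these equations says that the difference of $g$ and the endomorphism induced by $\mu_1$ is the coboundary of the first order part of the operations.
\end{proof}

We normalize signs so that the lemma holds as stated both for Floer modules and for matrix factorizations. The opposite convention for matrix factorizations replaces $W-\lambda$ by $\lambda-W$ throughout.

\section{The mirror surface}

In this section we describe the algebraic side. Let $X$ be a monotone del Pezzo surface of degree $d\le5$, and put $\tau=W-w$.

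\subsection{The complement of the divisor}

Trade all corners of the base for nodes, so that the preimage of the boundary is an anticanonical symplectic torus $D$. Slide the nodes close to the center. The preimage of a small convex neighborhood of the center containing them is a Liouville domain $M\subset X-D$, in which $L$ is exact and graded.

\begin{theorem}[Hacking-Keating \cite{hk1,hk2}]\label{thm:hk}
There is a $\Z$-graded equivalence $\Phi$ from the split-closed derived wrapped Fukaya category of $M$ to $D^b\Coh(Y)$. For every $(-2)$-curve $C\subset Y$ and every integer $n$, the sheaf $\cO_C(n)$ is the image of an embedded Lagrangian sphere.
\end{theorem}

The Liouville flow moves these spheres into $M$. By \cite{ganatra:thesis,cdgg}, the closed-open map identifies $SH^0(M)$ with the degree zero Hochschild cohomology of the wrapped category, which is $H^0(Y,\cO)=\C[\tau]$. A finite-length $\C[H_1(L)]$-module $V$ defines a local system on $L$. The class $\tau$ acts on all the objects $(L,V)$ as multiplication by a single Laurent polynomial
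\[ \tau_L\in\C[H_1(L)], \]
namely the count of half-cylinders asymptotic to $\tau$ with boundary in $L$.

\subsection{Hochschild cohomology}

Let $Z$ be a connected union of components of $Y_w$. Denote by $\A_Z$ the full subcategory with objects $\cO_C$ and $\cO_C(-1)$ for $C\subset Z$. These sheaves split-generate the category $\Perf_Z(Y)$ of perfect complexes supported on $Z$. Let $\widehat Y_Z$ be the formal neighborhood of $Z$.

\begin{lemma}\label{lem:hh}
We have $HH^n(\A_Z)=\bigoplus_{i+j=n}H^i(\widehat Y_Z,\wedge^jT)$. In particular this vanishes for $n<0$, and $HH^0(\A_{Y_w})=\C[[\tau]]$.
\end{lemma}

\begin{proof}
Modules over $\A_Z$ are quasi-coherent complexes supported on $Z$. The kernel of their identity functor is the local cohomology $R\Gamma_Z\cO_\Delta$ of the diagonal. Thus the Hochschild complex is $R\Hom(R\Gamma_Z\cO_\Delta,\cO_\Delta)$, the derived sections of the completion along $Z$ of $\bigoplus\wedge^jT[-j]$. The last statement is the theorem on formal functions.
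\end{proof}

\subsection{Matrix factorizations}

Let $P$ be a function on $\widehat Y_Z$ with coefficients in $R$ that vanishes on $Z$. For a component $C\subset Z$ with defining section $s_C$, choose line bundles $\mathcal L$ of degrees $0$ and $-1$ on $C$. Put $\mathcal L(-C)$ in degree $-1$ and $\mathcal L$ in degree $0$, and equip their sum with the operator
\begin{equation}\label{eq:mf}
s_C+q\,(P/s_C).
\end{equation}
Its square is $qP$, and at $q=0$ it resolves $\mathcal L|_C$. The \v Cech complexes of morphisms between these objects form a graded deformation $\B_Z(P)$ of $\A_Z$. Its class is $P$. Indeed, by Lemma \ref{lem:action} the class acts as $P$ on every perfect complex supported on $Z$, and functions act faithfully on these. Setting $q=1$ gives a full subcategory of the matrix factorizations of $P$.

Let $Z_0$ be the union of all components of $Y_w$ except one of multiplicity one. It is an ADE configuration of $9-d$ curves and contains the singular locus of $Y_w$. For an algebraically closed field $K\supset\C$, let $\widetilde S$ be the minimal resolution of $\Spec K[[\xi,\eta]]^\Gamma$. For $K=\C$ its completion along the exceptional locus is $\widehat Y_{Z_0}$. In particular $\tau$ becomes an invariant series
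\[ f\in\C[[\xi,\eta]]^\Gamma . \]
The divisor of $\tau$ is reduced away from $Z_0$, so $f$ is reduced and has an isolated critical point.

\begin{proposition}\label{prop:mckay}
Let $P\in K[[\xi,\eta]]^\Gamma$ have an isolated critical point and $P(0)=0$. The factorizations \eqref{eq:mf} with $q=1$ and $C\subset Z_0$ split-generate $\MF(\widetilde S,P)\simeq\MF^\Gamma(P)$. This category is homologically smooth. Its Hochschild homology has dimension
\[ 9-d+\dim\Jac(P)^\Gamma , \]
which is at least $5$ if $d=5$ and at least $11-d$ if $d\le4$. Moreover $\MF(Y,\tau)\simeq\MF^\Gamma(f)$, and it is split-generated by the factorizations \eqref{eq:mf} of $\tau$ with $C\subset Y_w$.
\end{proposition}

\begin{proof}
The statement is a form of the McKay correspondence. By Orlov \cite{orlov:mf,orlov:formal}, $\MF$ is the split closure of the singularity category of the zero fiber. It is split-generated by sheaves supported on the singular locus, and depends only on the formal neighborhood of that locus. This gives the statements on generation, and reduces $\MF(Y,\tau)$ to $\MF(\widetilde S,f)$. The equivalence of Kapranov-Vasserot \cite{kv} is linear over the ring of invariants, so it identifies $\MF(\widetilde S,P)$ with $\MF^\Gamma(P)$.

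The latter category is smooth by Dyckerhoff \cite{dyckerhoff}, since crossed products with finite groups preserve smoothness in characteristic zero. By Polishchuk-Vaintrob \cite{pv}, its Hochschild homology is the sum of $\Jac(P)^\Gamma$ and one line for each of the $9-d$ non-trivial conjugacy classes of $\Gamma$. The invariant part of the Jacobian ring contains $1$. If $d\le4$ then $\Gamma$ has no quadratic invariant, so the Hessian of $P$ is a non-zero invariant element of the maximal ideal of $\Jac(P)$.
\end{proof}

\section{Monotone del Pezzo surfaces}

In this section we prove Theorem \ref{thm:hms}. Until the final proof we assume $d\le5$.

\subsection{The deformation defined by the divisor}\label{sec:rel}

Consider the Lagrangian spheres that correspond to the objects of $\A_{Y_w}$. Choose perturbation data for which $D$ is holomorphic, the Hamiltonian terms vanish near $D$, and the almost complex structures are of contact type near $\partial M$. Weight each polygon $u$ in $X$ by $q^{D\cdot u}$. Since $D$ is anticanonical and the spheres are graded in its complement, the operations are homogeneous with $\deg q=2$. By the integrated maximum principle, the polygons that miss $D$ stay in $M$.

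All the spheres have the same curvature $qw'$ for some $w'\in\C$. Indeed, the differential for a pair of spheres squares to the difference of their curvatures. If this difference is non-zero, the coefficient of $q$ in the differential contracts the Floer complex in $M$. On the other hand, the Euler characteristic $-C\cdot C'$ of that complex is non-zero for equal or adjacent components $C,C'$.

We obtain a graded deformation $\A_q$ of $\A_{Y_w}$, which at $q=1$ is a full subcategory of $\Fuk(X)_{w'}$. By Lemma \ref{lem:hh} its class is a series $\kappa\in\C[[\tau]]$. Lemma \ref{lem:action}, applied to one of the spheres, shows that $\kappa(0)=0$.

\subsection{The class of the deformation}

We first choose a convenient diagram. For each potential in Table \ref{table}, the coefficient of $x^{-1}$ is a monomial times $(1+y)^n$ with $n\ge2$. The corresponding ray therefore carries at least two nodes. Slide one of them through the center, and let $L$ be the new monotone fiber. Its potential is obtained by a mutation with factor $1+y$ \cite{pt,vw}. The critical points with value different from $w$ are non-degenerate and have $y\neq-1$, so they remain critical points of $W_L$. Over the segment joining the two nodes lies a Lagrangian sphere $S\subset M$, which meets $L$ cleanly in a circle. We apply Theorem \ref{thm:hk} to this diagram.

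\begin{lemma}\label{lem:crit}
If $\rho$ is a critical point of $\tau_L$ with value $c$, then the fiber $\{\tau=c\}$ of $Y$ is singular.
\end{lemma}

\begin{proof}
We compare self-extensions on the two sides. The complex $E=\Phi(L,\rho)$ is supported on the fiber $Y'=\{\tau=c\}$, and its Ext algebra is $H^*(L)$. Every self-extension of $(L,\rho)$ is a local system of rank two. It is annihilated by $\tau_L-c$, which vanishes to second order at $\rho$.

Suppose that $Y'$ is smooth. A non-zero sheaf $G$ supported on $Y'$ has $\chi(G,G)=0$, so $\dim\Ext^1(G,G)\ge2$ by Serre duality. On a surface, the sum of these dimensions over the cohomology sheaves of $E$ is at most $\dim\Ext^1(E,E)=2$ \cite{bm}. Hence $E$ is a shift of a sheaf whose endomorphisms are scalars, and so of a sheaf on the elliptic curve $Y'$. The self-extensions annihilated by $\tau-c$ form the subspace $\Ext^1_{Y'}(E,E)$, which has dimension one. This is a contradiction.
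\end{proof}

\begin{proposition}\label{prop:class}
We have $w'=w$ and $\kappa=\tau$.
\end{proposition}

\begin{proof}
The proof evaluates $\kappa$ on local systems on $L$.

{\em Step 1: $\tau_L$ vanishes on a coset of a one-dimensional subtorus.} The function $\tau$ acts on $S$ by a scalar, so $\Phi(S)$ is supported on one fiber. That fiber is reducible, because $\chi(\Phi(S),\Phi(S))=2$. Hence the scalar is zero. By Po\'zniak \cite{pozniak}, $HF(S,(L,\rho))$ is the twisted cohomology of the circle $S\cap L$. It is non-zero on the coset where the holonomy of $\rho$ around the circle takes a certain value $\pm1$. Since $\tau$ is central, $\tau_L$ vanishes on this coset.

{\em Step 2: at every zero $\rho$ of $\tau_L$ we have, in the completed local ring,}
\begin{equation}\label{eq:key}
\kappa(\tau_L)=W_L-w' .
\end{equation}
Let $V=\C[H_1(L)]/\m_\rho^n$. The object $(L,V)$ is annihilated by $\tau^n$. Its image therefore lies in $\Perf_{Y_w}(Y)$, which is split-generated by the spheres. It follows that its Yoneda module $N$ over $\A_{Y_w}$ has degree zero endomorphism ring $V$, and that $\kappa$ acts on $N$ as $\kappa(\tau_L)$.

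Now count polygons in $X$ with one boundary arc on $L$, weighted by $q^{D\cdot u}$ and by parallel transport in $V$. These counts extend the operations of $N$ and commute with $\C[H_1(L)]$. They satisfy the module equations over $\A_q$, except for disk bubbling on constant strips, which makes the square of the differential equal to $q(W_L-w')$. Lemma \ref{lem:action} gives \eqref{eq:key} modulo $\m_\rho^n$ for every $n$.

{\em Step 3: $\tau_L=a(W_L-w)$ and $\kappa=\tau/a$ for some $a\ne0$.} By Steps 1 and 2, $\tau_L$ is non-constant and $d\tau_L\wedge dW_L=0$. Thus $\tau_L$ is algebraic over $\C(W_L)$. The generic fiber of $W_L$ is geometrically irreducible and $W_L$ is surjective, so $\tau_L$ is a polynomial in $W_L$.

If $c$ is a root of this polynomial, evaluating \eqref{eq:key} at a point where $W_L=c$ gives $c=w'$. Therefore $\tau_L=a(W_L-w')^n$ for some $a\ne0$ and $n\ge1$. Substituting in \eqref{eq:key} gives $n=1$ and $\kappa=\tau/a$.

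By Step 1, $W_L-w'$ is divisible by a binomial. The quotient is not a monomial, since the Newton polygon of $W_L$ is two-dimensional. So the fiber of $W$ over $w'$ is reducible or non-reduced, and $w'=w$.

{\em Step 4: $a=1$.} By Lemma \ref{lem:crit}, multiplication by $a$ preserves the set of non-zero critical values of $\tau$. For $d\le4$ this set has one element. For $d=5$ it consists of $(11\pm5\sqrt5)/2$, which have different absolute values.
\end{proof}

\subsection{Generation}

\begin{proof}[Proof of Theorem \ref{thm:hms}]
We exhibit smooth subcategories whose Hochschild homology has the dimension $12-d$ of $H^*(X)$.

Suppose first that $d\le5$. By Proposition \ref{prop:class} and Lemmas \ref{lem:unique} and \ref{lem:hh}, the deformations $\A_q$ and $\B_{Y_w}(\tau)$ are quasi-isomorphic. Set $q=1$. By Proposition \ref{prop:mckay}, the spheres generate a smooth subcategory of $D^\pi\Fuk(X)_w$ equivalent to $\MF(Y,W-w)$.

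Over every other critical value $\lambda$ there is a single critical point of $W$, and it is a non-degenerate critical point of $W_L$. By (F1) it defines a brane generating a category equivalent to $\MF(Y,W-\lambda)$. The total dimension of Hochschild homology is at least $5+2$ for $d=5$ and at least $(11-d)+1$ for $d\le4$. Theorem \ref{thm:gen} applies. It also shows that $D^\pi\Fuk(X)_\lambda$ vanishes at the regular values of $W$.

If $d\ge6$ then $X$ is toric, and the potential of the monotone toric fiber has $12-d$ critical points, all non-degenerate \cite{chooh,vw}. Since $\chi(Y)=12-d$, the map $W$ has no other critical points. By (F1) and Theorem \ref{thm:gen}, both sides have one point summand for each critical point.
\end{proof}

\section{Non-monotone surfaces}

In this section we prove Theorem \ref{thm:rat}. We keep the notation $X_0,t,\ell,E_j,\delta_j$ of the introduction.

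\subsection{An almost toric diagram}\label{sec:diagram}

The diagram that we use is a variant of the canonical form of Schmitz \cite{schmitz}. Give $X_0$ a toric diagram or a diagram from Table \ref{table}, and trade all corners for nodes. Let $h$ be the affine distance to the boundary, whose maximum is $t$. Fix a small $\eps>0$ with $t-\eps>\max\delta_j$, and slide all nodes into the interior of $M=\{h\ge t-\eps\}$.

\begin{lemma}\label{lem:diagram}
The manifold $X$ has an almost toric fibration with smooth divisor at infinity $D$ that agrees with that of $X_0$ over $M$. Outside $M$ the function $h$ generates a circle action. There is one node $\nu_j$ at each height $\delta_j$, whose eigenline is the level set of $h$. The spheres $E_j$ are invariant and join these nodes to $D$. Contracting them gives back $(X_0,D)$, by an identification that is the identity on $M$.
\end{lemma}

\begin{proof}
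We modify the base of $X_0$ below height $t-\eps$. This part of the base is an annulus foliated by closed straight lines. The line at height $s$ has length $l_0(s)=c_1\cdot([\omega_0]-sc_1)$. The function
\[ l(s)=l_0(s)-\sum_j\max(\delta_j-s,0) \]
is concave, equals $l_0$ near $t-\eps$, and has $l(0)=c_1\cdot[\omega]>0$. It is therefore positive. Replace the annulus by the region $\{0\le r\le l(s)\}$, with its two sides glued by integral shears. The breaks of $l$ are nodes with horizontal eigenlines, which we slide apart if they coincide. The new base carries an almost toric fibration \cite{symington}.

Replacing each $\delta_j$ by $\theta\delta_j$, $0<\theta\le1$, gives a deformation that is constant on $M$. For small $\theta$ the total space is the almost toric blow-up of $X_0$. For $\theta=1$ the symplectic class is $[\omega_0]-\sum\delta_jE_j$, so the total space is symplectomorphic to $X$ by McDuff \cite{mcduff}. The contractions of the $E_j$ for varying $\theta$ have constant symplectic class relative to $M$, and Moser's argument gives the last statement.
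\end{proof}

The Maslov index of a class $\beta$ with boundary in a fiber is $2D\cdot\beta$. A fiber outside $M$ bounds a {\em vertical disk}, invariant under the circle action and meeting $D$ once. Its area is the height of the fiber.

\begin{lemma}\label{lem:collar}
Let $L$ be a fiber at a height $s<t-\eps$ different from all $\delta_j$. Then $\Psi(L)=s$, and $W_L^\low$ is plus or minus the class of the vertical disk.
\end{lemma}

\begin{proof}
The proof is an area estimate for an adapted complex structure. Apply Karshon's theorem \cite{karshon} to the symplectic cut of $\{h\le t-\eps\}$. It shows that $N=\{h\le s\}$ has a neighborhood with an invariant K\"ahler structure, which is an open subset of a blown-up ruled surface over $D$. Let $\pi:N\to D$ be the holomorphic projection, and extend the complex structure to a tame $J$ on $X$. The torus $L$ is the preimage in $\partial N$ of a loop in $D$. After an equivariant Hamiltonian isotopy this loop avoids the images of the nodes.

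Let $\omega_s$ be the reduced form on $D$. The closed form $\omega-\pi^*\omega_s$ vanishes on $\partial N$, so its class is dual to a combination of $D$ and the $E_j$ with $\delta_j<s$. We find the coefficients by evaluating it on a vertical disk, and on the invariant disks joining the nodes to $\partial N$. For a stable disk $u$ bounding $L$ the result is
\[ \omega(u)=s\,D\cdot u+\sum_{\delta_j<s}(s-\delta_j)E_j\cdot u
 +\int_{u^{-1}(\operatorname{int}N)}u^*\pi^*\omega_s+\int_{u^{-1}(X-\operatorname{int}N)}u^*\omega . \]
To avoid transversality issues, apply the formula at regular heights $s'<s$ and let $s'\to s$. Both integrals are non-negative.

Suppose that $u$ has Maslov index two, so that $D\cdot u=1$. No non-constant component of $u$ lies in the torus $D$, so each meets $D$ non-negatively. Since $D\cdot E_j=1$, the sphere $E_j$ occurs in $u$ at most once. If it occurs, another component meets it. Hence $E_j\cdot u\ge0$ and $\omega(u)\ge s$.

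In the case of equality, $u$ lies in a single fiber of $\pi$ and is the vertical disk. The vertical disks are regular and their boundaries sweep out $L$ once. The lemma follows from Gromov compactness for regular structures close to $J$, together with (F3).
\end{proof}

\subsection{Tori for the exceptional spheres}

\begin{proposition}\label{prop:exc}
For each $i$ there is an almost toric fiber $L_i\subset X$, disjoint from the $E_j$ up to homology, with $\Psi(L_i)=\delta_i$ and
\[ W_{L_i}^\low=\pm[\beta_1]\pm[\beta_2]\pm[\beta_3]. \]
Here $\partial\beta_1,\partial\beta_2$ form a basis of $H_1(L_i)$ and $\beta_1+\beta_2-\beta_3=E_i$.
\end{proposition}

\begin{proof}
We construct the torus by two nodal slides and read off its disks from the nearby fibers, following Chekanov's method of versal deformations; compare \cite{stv}. A nodal slide changes the fibration only over an arbitrarily small neighborhood of the segment traversed \cite{evans,schmitz}. If the node passes through a point in a primitive direction $m$, the affine structure at that point changes by a half-shear. An integral affine function $g$ with $dg(m)=-1$ becomes $\min(g,g+g')$, where $g'$ is a primitive affine function vanishing on the eigenline.

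The diagram of $X_0$ has a node $\nu_0$ whose eigenline descends in a primitive direction $m$ with $dh(m)=-1$. In the toric case any corner gives such a node, and in Table \ref{table} the coefficient of $x^{-1}$ does. Slide the nodes $\nu_j$ off this eigenline, and let $p$ be its point at height $\delta_i$. Slide $\nu_i$ horizontally until it is close to $p$. Then slide $\nu_0$ down to just below $p$.

In suitable integral affine coordinates centered at $p$ we now have $h=\delta_i+\min(u_1,u_2)$, and $\nu_i$ lies on the positive $u_2$-axis. Finally slide $\nu_i$ along its eigenline to just past $p$. In new integral affine coordinates,
\begin{equation}\label{eq:germ}
h=\delta_i+\min(u_1,\,u_2,\,u_1+u_2).
\end{equation}
Let $L_i$ be the fiber over $p$, and let $L_u$ be the fiber over a nearby point $u$. For generic $u$ the slides can be undone away from $u$. So $L_u$ is symplectomorphic to a fiber of the original fibration at height $h(u)$. By Lemma \ref{lem:collar}, $\Psi(L_u)=h(u)$ and $W^\low_{L_u}$ is a single class up to sign.

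Transport a regular almost complex structure from $L_i$ to $L_u$ by a small diffeomorphism. It remains tame, the numbers $n_\beta$ do not change, and the area of $\beta$ changes by $\langle u,\partial\beta\rangle$. By Gromov compactness only finitely many classes have area below a given bound, uniformly for small $u$. Hence
\[ \Psi(L_u)=\Psi(L_i)+\min_\beta\langle u,\partial\beta\rangle , \]
where $\beta$ runs over the classes in $W^\low_{L_i}$.

Comparison with \eqref{eq:germ} shows that $\Psi(L_i)=\delta_i$, and that the convex hull of the boundaries $\partial\beta$ is the triangle with vertices $(1,0),(0,1),(1,1)$. This triangle has no other lattice points. The part of $W_{L_i}^\low$ belonging to a vertex is $W^\low_{L_u}$ for suitable $u$, so it is a single class $\beta_n$ up to sign.

It remains to identify the class $e=\beta_1+\beta_2-\beta_3$, which has zero boundary and $c_1(e)=1$. Take a strip in the base that runs along the eigenline of $\nu_0$ to the boundary, contains the image of $E_i$, and contains no nodes other than $\nu_0,\nu_i$. The last two slides take place in this strip, and its preimage contains representatives of the vertical disks. The preimage is obtained from a thickened solid torus by attaching two $2$-handles, and it is simply connected. Its second homology therefore has rank one and is generated by $E_i$. Thus $e=E_i$. Since $L_i$ is null-homologous, each $E_j$ is homologous to a surface disjoint from it.
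\end{proof}

\subsection{The terminal surface}

Call {\em terminal branes} the branes produced by the following two propositions. For these we use almost complex structures that are standard near the $E_j$. They descend to tame structures on $X_0$, and we put $z_j=T^{t-\delta_j}$. A disk or polygon $u$ has $E_j\cdot u\ge0$. Rigid curves in $X_0$ miss the blown-up points for generic data. So the counts of curves with all $E_j\cdot u=0$ are the corresponding counts in $X_0$.

\begin{proposition}\label{prop:ruled}
If $X_0$ is a sphere bundle with $\ell>0$, then there is a fiber $L\subset M$ whose potential in $X$ has four non-degenerate critical points. Their critical values have valuation $t$.
\end{proposition}

\begin{proof}
We solve for the critical points one variable at a time. The set $\{h=t\}$ is a segment of length $\ell$; let $L$ be the fiber over its midpoint. For the toric complex structure its potential in $X_0$ is
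\[ T^t\bigl(y+y^{-1}+T^{\ell/2}(x+y^ax^{-1})\bigr),\qquad a\in\{0,1\}, \]
by \cite{chooh}. Take two fibers $F_\pm$ of the ruling, one on each side of $L$. Their intersections with $M$ extend by invariant disks to disjoint symplectic spheres in $X$ that miss the $E_j$. Choose $J$ making these spheres holomorphic. For $\beta\in H_2(X,L)$ we have
\[ \omega(\beta)=t\mu(\beta)/2+(\ell/2)(F_++F_-)\cdot\beta+\sum(t-\delta_j)E_j\cdot\beta , \]
and the exponent of $x$ in $\partial\beta$ is $(F_+-F_-)\cdot\beta$. Both identities can be checked on the $E_j$ and the four toric disk classes. It follows that
\[ T^{-t}W_L=G(y)+T^{\ell/2}H(x,y), \]
where $G$ and $H$ have coefficients in $\Lambda_0$.

The terms without $z_j$ form a potential for $L$ in $X_0$, where the classes of Maslov index zero have area in $(\ell/2)\Z$. By (F3), modulo $\Lambda_+$ we have
\[ G\equiv y+y^{-1},\qquad H\equiv x+y^ax^{-1}+(y-y^{-1})g(x,y) \]
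for some Laurent polynomial $g$. The equations $T^{-t}\partial_yW_L=0$ and $\partial_xH=0$ thus reduce to a system with the four simple solutions $y=\pm1$, $x^2=y^a$. Hensel's lemma lifts them to non-degenerate critical points.
\end{proof}

\begin{proposition}\label{prop:terminal}
Suppose that $X_0$ is a del Pezzo surface of degree $d$, with monotone fiber $L$. Each non-degenerate critical point of the potential of $L$ in $X_0$ lifts to one in $X$. If $d\le5$, the spheres corresponding to $\A_{Z_0}$ generate a smooth subcategory of the Fukaya category of $X$. It is equivalent to $\MF^\Gamma(T^tf')$, where $f'\in\Lambda_0[[\xi,\eta]]^\Gamma$ reduces to $f$, and its curvature is $T^tw$ to leading order.
\end{proposition}

\begin{proof}
We regard the $z_j$ as formal variables and deform the monotone case. The symplectic class relative to $M$ is dual to $tD+\sum(t-\delta_j)E_j$. So $T^{-t}W_L$ reduces modulo $\Lambda_+$ to the potential in $X_0$, and the first statement follows from Hensel's lemma.

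Let $R=\C[[z_1,\dots,z_k]]$, with maximal ideal $\m$. Weight each polygon with boundary on the spheres by $q^{D\cdot u}\prod z_j^{E_j\cdot u}$. As in Section \ref{sec:rel}, the spheres have a common curvature. We obtain an $A_\infty$ structure $\mu_0+q\mu_1+\cdots$ over $R[q]$, in which $\mu_0$ now depends on the $z_j$. By Proposition \ref{prop:class}, its reduction modulo $\m$ is a graded deformation of $\A_{Z_0}$ with class $f$. Pass to a minimal model of $\A_{Z_0}$.

We claim that $\mu_0$ is a trivial deformation of $\A_{Z_0}$. Suppose that it is trivial modulo $\m^n$. Let $\sigma\in HH^2(\A_{Z_0})$ be the class of the coefficient of a monomial of degree $n$ in $\mu_0$. The coefficient of the same monomial in the equation $[\mu_0,\mu_1]=0$ shows that
\[ [\sigma,f]=0\in HH^1(\A_{Z_0})=H^0(\widehat Y_{Z_0},T). \]
By Lemma \ref{lem:hh}, $\sigma$ is the sum of a bivector field and a class in $H^1(T)$. The bracket $[\sigma,f]$ is the contraction of the bivector field with $df$. Since $Y$ is a surface and $f$ is non-constant, the bivector field vanishes.

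The structure $\mu_0$ is uncurved, so $\sigma$ acts as zero on each object $\cO_C$. By Burns-Wahl \cite{bw}, the map
\[ H^1(\widehat Y_{Z_0},T)\to\bigoplus_{C\subset Z_0}H^1(C,N_C)=\bigoplus_{C\subset Z_0}\Ext^2(\cO_C,\cO_C) \]
is an isomorphism. Hence $\sigma=0$. A primitive of $\sigma$ has no component of length zero, because the objects have no first self-extensions. So $\mu_0$ is trivial modulo $\m^{n+1}$, and the claim follows by induction.

We now have a graded deformation of $\A_{Z_0}$ over $R$. Its class is a series $P\in R[[\xi,\eta]]^\Gamma$ that vanishes at the origin and reduces to $f$. By Lemma \ref{lem:unique} the deformation is quasi-isomorphic to $\B_{Z_0}(P)$. Substitute $z_j=T^{t-\delta_j}$ and $q=T^t$, and let $f'$ be the image of $P$. On the symplectic side this gives the Fukaya category of the spheres in $X$, after rescaling generators by their actions. On the algebraic side it gives the factorizations \eqref{eq:mf} of $T^tf'$ over $\Lambda$; the comparison map is a quasi-isomorphism modulo $q$, and so a quasi-isomorphism.

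Since $f$ has an isolated critical point, we have $(\xi,\eta)^n\subset(\partial f)+(\xi,\eta)^{n+1}$ for some $n$. This is a maximal rank condition on finitely many coefficients, so it holds for $f'$ as well. Thus $f'$ has an isolated critical point, and Proposition \ref{prop:mckay} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rat}]
It remains to check orthogonality and to count. By Proposition \ref{prop:exc}, the potential $T^{-\delta_i}W_{L_i}$ reduces to $\pm x\pm y\pm xy$. This has one critical point, which is non-degenerate and lifts to a non-degenerate critical point $\rho_i$. At $\rho_i$ the three leading terms take the values $c,c,-c$, where $c$ has valuation $\delta_i$.

So the curvature of $(L_i,\rho_i)$ has valuation $\delta_i$. By (F2), $E_j$ acts on it as $c\,(E_j\cdot E_i)$ plus terms of higher valuation. It follows that the branes $(L_i,\rho_i)$ are mutually orthogonal, even when some of the $\delta_i$ coincide. They are orthogonal to the terminal branes, whose curvatures have valuation at least $t$.

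Among the terminal branes, take the four of Proposition \ref{prop:ruled} if $\ell>0$, and all $12-d$ critical points if $X_0$ is a toric del Pezzo surface. If $d\le5$, take the spheres and the critical points lying over the values different from $w$. The chosen local systems are mutually orthogonal by (F1), and their curvatures differ from that of the spheres.

By Proposition \ref{prop:mckay}, these branes contribute at least $\chi(X_0)$ to the dimension of Hochschild homology. The total is at least $\chi(X_0)+k=\dim H^*(X)$, and Theorem \ref{thm:gen} completes the proof.
\end{proof}

\section{Explicit computations for del Pezzo surfaces}\label{sec:compute}

In this section we make the non-semisimple summands explicit. For $d\ge5$ the singular fibers of $W$ have only nodes, so the monotone Fukaya category consists of $12-d$ point summands. For $d\le4$ the fiber $Y_w$ is non-reduced, which is why the critical locus of the disk potential is not isolated.

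\begin{proposition}
Let $X$ be a monotone del Pezzo surface of degree $d\le4$. Then $D^\pi\Fuk(X)_w\simeq\MF^\Gamma(f)$ and $\dim\Jac(f)^\Gamma=2$. In Klein's coordinates, the lowest order term of $f$ is a non-zero multiple of the following form:
\[\begin{array}{c|l|l}
d&\Gamma&\text{leading form}\\ \hline
4&\text{binary dihedral}&\xi^2\eta^2\\
3&\text{binary tetrahedral}&\xi\eta(\xi^4-\eta^4)\\
2&\text{binary octahedral}&\xi^8+14\xi^4\eta^4+\eta^8\\
1&\text{binary icosahedral}&\xi\eta(\xi^{10}+11\xi^5\eta^5-\eta^{10})
\end{array}\]
\end{proposition}

\begin{proof}
The equivalence follows from Theorem \ref{thm:hms} and Proposition \ref{prop:mckay}. Since the open-closed map is an isomorphism, the lower bound in that proposition is attained.

The trivalent curve of $Z_0$ is the quotient by $\Gamma$ of the exceptional line in the blow-up of $\C^2$ at the origin. An invariant series of order $2n$ vanishes to order $n$ along it. In the fibers $I_1^*$, $IV^*$, $III^*$, $II^*$ this curve has multiplicity $2$, $3$, $4$, $6$. Hence $f$ has order $4$, $6$, $8$, $12$ respectively. In each case the invariants of that degree are spanned by the form shown.
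\end{proof}

\begin{example}
For the del Pezzo surface of degree one, the quantum cohomology has rank eleven. The eigenvalue $372$ contributes rank one, and is generated by the monotone torus with the local system $(x,y)=(1/3,2/3)$. The eigenvalue $-60$ contributes rank ten, and is generated by spheres. Eight of these ten dimensions come from the non-trivial conjugacy classes of the binary icosahedral group. The remaining two are spanned by $1$ and the Hessian of $f$, whose leading term is Klein's invariant of degree twenty.
\end{example}

\begin{thebibliography}{99}

\bibitem{abouzaid} M. Abouzaid. A geometric criterion for generating the Fukaya category. {\em Publ. Math. IH\'ES} 112 (2010).

\bibitem{afooo} M. Abouzaid, K. Fukaya, Y.-G. Oh, H. Ohta, and K. Ono. Quantum cohomology and split generation in Lagrangian Floer theory. arXiv:2606.12257.

\bibitem{ako} D. Auroux, L. Katzarkov, and D. Orlov. Mirror symmetry for del Pezzo surfaces: vanishing cycles and coherent sheaves. {\em Invent. Math.} 166 (2006).

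\bibitem{bm} T. Bridgeland and A. Maciocia. Complex surfaces with equivalent derived categories. {\em Math. Z.} 236 (2001).

\bibitem{bw} D. Burns and J. Wahl. Local contributions to global deformations of surfaces. {\em Invent. Math.} 26 (1974).

\bibitem{cdgg} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, and R. Golovko. Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors. {\em Ann. Sci. \'ENS} 57 (2024).

\bibitem{flips} F. Charest and C. Woodward. Floer cohomology and flips. {\em Mem. Amer. Math. Soc.} 279 (2022).

\bibitem{chooh} C.-H. Cho and Y.-G. Oh. Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds. {\em Asian J. Math.} 10 (2006).

\bibitem{dyckerhoff} T. Dyckerhoff. Compact generators in categories of matrix factorizations. {\em Duke Math. J.} 159 (2011).

\bibitem{evans} J. Evans. {\em Lectures on Lagrangian torus fibrations}. Cambridge University Press, 2023.

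\bibitem{el} J. Evans and Y. Lekili. Generating the Fukaya categories of Hamiltonian $G$-manifolds. {\em J. Amer. Math. Soc.} 32 (2019).

\bibitem{fukaya} K. Fukaya. Cyclic symmetry and adic convergence in Lagrangian Floer theory. {\em Kyoto J. Math.} 50 (2010).

\bibitem{ganatra:thesis} S. Ganatra. Symplectic cohomology and duality for the wrapped Fukaya category. arXiv:1304.7312.

\bibitem{ganatra:auto} S. Ganatra. Automatically generating Fukaya categories and computing quantum cohomology. arXiv:1605.07702.

\bibitem{hk1} P. Hacking and A. Keating. Homological mirror symmetry for log Calabi-Yau surfaces. {\em Geom. Topol.} 26 (2022).

\bibitem{hk2} P. Hacking and A. Keating. Symplectomorphisms of some Weinstein 4-manifolds. arXiv:2112.06797.

\bibitem{kv} M. Kapranov and E. Vasserot. Kleinian singularities, derived categories and Hall algebras. {\em Math. Ann.} 316 (2000).

\bibitem{karshon} Y. Karshon. Periodic Hamiltonian flows on four dimensional manifolds. {\em Mem. Amer. Math. Soc.} 141 (1999).

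\bibitem{kk} Y. Karshon and L. Kessler. Distinguishing symplectic blowups of the complex projective plane. {\em J. Symplectic Geom.} 15 (2017).

\bibitem{keating} A. Keating. Homological mirror symmetry for hypersurface cusp singularities. {\em Selecta Math.} 24 (2018).

\bibitem{lazzarini} L. Lazzarini. Relative frames on $J$-holomorphic curves. {\em J. Fixed Point Theory Appl.} 9 (2011).

\bibitem{lmn} T.-J. Li, J. Min, and S. Ning. Almost toric presentations of symplectic log Calabi-Yau pairs. arXiv:2303.09964.

\bibitem{lutz} W. Lutz. Mirrors to del Pezzo surfaces and the classification of $T$-polygons. {\em SIGMA} 20 (2024).

\bibitem{mcduff} D. McDuff. From symplectic deformation to isotopy. In {\em Topics in symplectic 4-manifolds}, International Press, 1998.

\bibitem{orlov:formal} D. Orlov. Formal completions and idempotent completions of triangulated categories of singularities. {\em Adv. Math.} 226 (2011).

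\bibitem{orlov:mf} D. Orlov. Matrix factorizations for nonaffine LG-models. {\em Math. Ann.} 353 (2012).

\bibitem{pt} J. Pascaleff and D. Tonkonog. The wall-crossing formula and Lagrangian mutations. {\em Adv. Math.} 361 (2020).

\bibitem{pv} A. Polishchuk and A. Vaintrob. Chern characters and Hirzebruch-Riemann-Roch formula for matrix factorizations. {\em Duke Math. J.} 161 (2012).

\bibitem{pozniak} M. Po\'zniak. Floer homology, Novikov rings and clean intersections. In {\em Northern California Symplectic Geometry Seminar}, Amer. Math. Soc., 1999.

\bibitem{sanda} F. Sanda. Computation of quantum cohomology from Fukaya categories. {\em Int. Math. Res. Not.} (2021).

\bibitem{schmitz} J. Schmitz. Nodal tangles. arXiv:2506.23754.

\bibitem{seidel:icm} P. Seidel. Fukaya categories and deformations. {\em Proceedings of the ICM}, Beijing, 2002.

\bibitem{seidel:quartic} P. Seidel. Homological mirror symmetry for the quartic surface. {\em Mem. Amer. Math. Soc.} 236 (2015).

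\bibitem{stv} E. Shelukhin, D. Tonkonog, and R. Vianna. Geometry of symplectic flux and Lagrangian torus fibrations. {\em J. Topol.} 17 (2024).

\bibitem{sheridan} N. Sheridan. On the Fukaya category of a Fano hypersurface in projective space. {\em Publ. Math. IH\'ES} 124 (2016).

\bibitem{symington} M. Symington. Four dimensions from two in symplectic topology. {\em Proc. Sympos. Pure Math.} 71 (2003).

\bibitem{tonkonog} D. Tonkonog. String topology with gravitational descendants, and periods of Landau-Ginzburg potentials. arXiv:1801.06921.

\bibitem{vw} S. Venugopalan and C. Woodward. Tropical disk potentials for almost toric manifolds. arXiv:2604.03161.

\bibitem{vwx} S. Venugopalan, C. Woodward, and G. Xu. Fukaya categories of blowups. {\em J. Inst. Math. Jussieu} 25 (2026).

\bibitem{vianna} R. Vianna. Infinitely many monotone Lagrangian tori in del Pezzo surfaces. {\em Selecta Math.} 23 (2017).

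\bibitem{woodward} C. Woodward. Holomorphic disks and tropical Lagrangians. arXiv:2604.27079.

\end{thebibliography}

\end{document}
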